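# Multipoint crossover distributions for the KPZ equation at finite time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Corwin and Quastel computed the one-point distribution of the KPZ equation with half-Brownian initial data. We compute the joint distribution at any number of spatial points, at any finite time. We do the same for narrow wedge data and for two-sided Brownian data with arbitrary drifts, including the stationary case. The answer is an absolutely convergent series of explicit contour integrals. The main new ingredient is a positivity estimate for the Gamma-function cross terms that obstructed earlier approaches.

## 1. Introduction

Let $Z$ solve the stochastic heat equation $\partial_tZ=\frac12\partial_x^2Z+Z\xi$, where $\xi$ is space-time white noise. Then $\log Z$ is the Hopf–Cole solution of the KPZ equation. Let $B$ be an independent two-sided Brownian motion and let $a,b\in\mathbb R$. We consider three initial conditions:

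- *narrow wedge:* $Z(0,\cdot)=\delta_0$;
- *half-Brownian:* $Z(0,x)=\mathbf 1_{x\ge0}\,e^{B(x)+ax}$;
- *Brownian:* $Z(0,x)=e^{B(x)+ax}$ for $x\geq0$, and $Z(0,x)=e^{B(x)+bx}$ for $x<0$.

### 1.1 Previous results

**One point.** The narrow wedge law was found in [ACQ, SS]. The main theorem of Corwin and Quastel [CQ] gives the half-Brownian law, as the limit of weakly asymmetric exclusion at the edge of a rarefaction fan. Borodin, Corwin and Ferrari [BCF] extended it to several spikes. Borodin, Corwin, Ferrari and Vető [BCFV] treated Brownian data with $a\le b$.

**Several points, $t\to\infty$.** The rescaled solution converges [QS, Vir, Wu] to the KPZ fixed point, whose multipoint laws are known [MQR]. These results give no formula at finite $t$.

**Several points, finite $t$.** The replica formula of Prolhac and Spohn [PS] rests on a factorization assumption. It amounts to discarding certain cross terms [Dot, ISS]. Similar cross terms appear in the two-point formula of Nguyen and Zygouras [NZ] for the log-gamma polymer, where the lack of a bound on them left the asymptotics conditional.

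Dimitrov [Dim] controlled the cross terms for the stochastic six-vertex model, for two points and sufficiently small parameters. The KPZ equation arises when the parameter $q$ tends to $1$, and he identifies removing the smallness restriction as a first step towards it. To my knowledge, no formula for the joint law at two or more points has been proved at finite time for any of the three initial conditions.

### 1.2 The result

Fix $t>0$, points $x_1<\dots<x_m$, and $u_1,\dots,u_m>0$. Put $c_j=-x_j/t$ and choose $\delta$ with
$$0<\delta\le \frac{d}{16m^2},\qquad d=\min\{1,\ c_1-c_2,\ \dots,\ c_{m-1}-c_m\}.\tag{1}$$

A *configuration* consists of finite lists $z^j$ of points on $c_j+\delta+i\mathbb R$ and $w^j$ of points on $c_j-\delta+i\mathbb R$, for $1\le j\le m$. Their lengths are $|z^j|$ and $|w^j|$. A function of lists means the product over entries, so $F(z)=\prod_iF(z_i)$ and $\Gamma(z-w)=\prod_{i,k}\Gamma(z_i-w_k)$. A star omits the diagonal: $\Gamma^*(z-z)=\prod_{i\ne k}\Gamma(z_i-z_k)$. Define
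$$\Delta=\prod_{j}\frac{\Gamma(z^j-w^j)\,\Gamma(w^j-z^j)}{\Gamma^*(z^j-z^j)\,\Gamma^*(w^j-w^j)}\ \prod_{j<l}\frac{\Gamma(z^j-w^l)\,\Gamma(w^j-z^l)}{\Gamma(z^j-z^l)\,\Gamma(w^j-w^l)},$$
$$E_j(z)=u_j^{\,z}\exp\Big(\frac{tz^3}6+\frac{x_jz^2}2-\frac{tz}{24}\Big).$$

For a *sector* $(\sigma,\tau)\in\{0,1\}^2$ and a function $\Phi$ of configurations, put
$$\langle\Phi\rangle_{\sigma\tau}=\frac{E_1(b)^\tau}{E_m(a)^\sigma}\sum\frac1{\prod_j|z^j|!\,|w^j|!}\int\Phi\,\Delta\prod_j\frac{E_j(z^j)}{E_j(w^j)}\,dz\,dw .$$
The sum is over all lengths with $|z^j|-|w^j|=\sigma\mathbf 1_{j=m}-\tau\mathbf 1_{j=1}$. Lines are oriented upward, and every contour differential in this paper includes a factor $1/2\pi i$. Apart from $\Phi$, each term depends on $u$ only through $\prod_ju_j^{S_j}$, where
$$S_j=\sum_iz^j_i-\sum_iw^j_i+\tau b\,\mathbf 1_{j=1}-\sigma a\,\mathbf 1_{j=m},\qquad S=\sum_jS_j .$$

When drifts are present, take $\delta\notin\{|a-c_m|,|b-c_1|\}$ and set
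$$A_0=\mathbf 1_{a<c_m+\delta}\prod_j\frac{\Gamma(w^j-a)}{\Gamma(z^j-a)},\qquad A_1=\mathbf 1_{a>c_m-\delta}\,\frac{\Gamma(a-z^m)}{\Gamma(a-w^m)},$$
$$B_0=\mathbf 1_{b>c_1-\delta}\prod_j\frac{\Gamma(b-z^j)}{\Gamma(b-w^j)},\qquad B_1=\mathbf 1_{b<c_1+\delta}\,\frac{\Gamma(w^1-b)}{\Gamma(z^1-b)}.$$
Finally let $C_{00}=\Gamma(b-a)$ and $C_{01}=C_{10}=1$. Let $C_{11}=1$ if $m\ge2$, and $C_{11}=\Gamma(a-b)$ if $m=1$.

**Theorem 1.** *Let $Y=\sum_ju_jZ(t,x_j)$.*

1. *For narrow wedge data, $\mathbb Ee^{-Y}=\langle1\rangle_{00}$.*
2. *For half-Brownian data with any drift $a$, $\ \mathbb Ee^{-Y}=\langle A_0\rangle_{00}+\langle A_1\rangle_{10}$.*
3. *For Brownian data with any drifts $a,b$ (with $a\ne b$ if $m=1$),*
$$\mathbb Ee^{-Y}=\sum_{\sigma,\tau}C_{\sigma\tau}\Big\langle\frac{A_\sigma B_\tau}{\Gamma(b-a-S)}\Big\rangle_{\sigma\tau}.$$
4. *In each case, $\mathbb P\big(Z(t,x_j)\le1/u_j\text{ for all }j\big)$ is given by the same formula with the factor $\prod_j\Gamma(1-S_j)^{-1}$ inserted in every bracket.*

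*All the series and integrals converge absolutely.*

The case $m=1$, $a=0$ of parts 2 and 4 is the edge crossover distribution of [CQ]. The excluded case $m=1$, $a=b$ is the one solved in [BCFV]. The theorem concerns a single time; we do not treat multi-time laws.

**Corollary 2.** *In the setting of [CQ, Theorem 3], with $X_1<\dots<X_m$, the probability that $h^{\rm fluc}_\gamma\ge2^{-1/3}(X_j^2-s_j)$ at all $m$ positions converges. The limit is given by parts 2 and 4 of Theorem 1 with*
$$a=0,\qquad t=T,\qquad x_j=2^{1/3}T^{2/3}X_j,\qquad \log u_j=\tfrac T{24}-(T/2)^{1/3}(s_j-X_j^2).$$

This follows from the process-level convergence in [CQ, Theorem 7], because our distribution function is continuous. Also, by time reversal, part 1 gives the Laplace transform of $Z(t,0)$ for every initial condition $\sum_ju_j\delta_{x_j}$.

### 1.3 Method and standard facts

The cross terms are the factors of $\Delta$ with $j<l$. They cannot usefully be bounded alone. We view the whole of $|\Delta|$ as the Boltzmann weight of a Coulomb gas and prove that its regularized energy is nonnegative in every Fourier mode (Section 2). This is in the spirit of classical stability arguments [Rue]. The estimate holds for the $q$-deformation too, uniformly in $q$.

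It yields an $m$-point formula for the stochastic six-vertex model for all $q$ (Section 3). We then choose a KPZ limit in which the contours need no deformation (Sections 4 and 5). Section 6 removes the remaining restrictions on $a,b$.

We use these standard facts. The solution is given by its Wiener chaos series, and $Z(t,x)=\int\mathcal Z(t,x;y)Z(0,y)\,dy$, where the fundamental solution $\mathcal Z$ is positive and $L^2$-continuous in $y$. Let $\mathcal N_t$ be the heat kernel. The ratio $\mathcal Z(t,x;y)/\mathcal N_t(x-y)$ has mean one, a law independent of $x,y$, and finite moments of all positive and negative orders [BC, ACQ, MF].

Constants $C,c>0$ may change from line to line.

## 2. The stability estimate

Let $q=e^{-\varepsilon}\in(0,1)$, $(v)_\infty=\prod_{k\ge0}(1-vq^k)$ and $[s]=(q^s)_\infty$. The $q$-Gamma function $\Gamma_q(s)=(1-q)^{1-s}[1]/[s]$ tends to $\Gamma(s)$ as $\varepsilon\to0$. Let $\Delta_q$ be $\Delta$ with $\Gamma_q$ in place of $\Gamma$.

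If $|z^j|=|w^j|=n_j$ and $n=\sum n_j$, then
$$\Delta_q=\big((1-q)[1]\big)^{2n}\prod_j\frac{[z^j-z^j]^*[w^j-w^j]^*}{[z^j-w^j][w^j-z^j]}\prod_{j<l}\frac{[z^j-z^l][w^j-w^l]}{[z^j-w^l][w^j-z^l]}.\tag2$$

**Lemma 3.** *Let $c_1>\dots>c_m$ be any reals and let $\delta$ satisfy (1). For every $\varepsilon>0$ and every configuration with $|z^j|=|w^j|=n_j$,*
$$|\Delta_q|\le\delta^{-2n}\exp\Big(-\varepsilon\delta\sum_jn_j^2\Big).$$
*In particular $|\Delta|\le\delta^{-2n}$.*

*Proof.* Write $[s]=(1-q^s)[s+1]$ in (2). For two points on the same line use
$$|1-q^{iy}|\le e^{\varepsilon\delta/2}|1-q^{\delta+iy}|.$$
Then restore the $2n$ omitted diagonal factors, each of which now equals $(1-q^\delta)[1]$. For $s=w^j_i-z^j_k$ use $|1-q^s|=e^{2\varepsilon\delta}|1-q^{-s}|$. Every remaining factor can be expanded by
$$\log|1-q^s|=-\sum_{k\ge1}\frac{\operatorname{Re}q^{ks}}k\quad(\operatorname{Re}s>0),\qquad\log\big|[s+1]\big|=-\sum_{k\ge1}\frac{\operatorname{Re}q^{ks}}{k(e^{\varepsilon k}-1)}\quad(\operatorname{Re}s>-1).$$
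The result is
$$|\Delta_q|\le\Big(\frac{1-q}{1-q^\delta}\Big)^{2n}\exp\Big(-\varepsilon\delta\sum_jn_j^2-\sum_{k\ge1}\frac{\mathcal Q(\varepsilon k)}k\Big),$$
where
$$\begin{aligned}\mathcal Q(\kappa)={}&\sum_j\Big((e^{-h}+g)(|U_j|^2+|V_j|^2)-2(e^{-2h}+g\cosh2h)\operatorname{Re}U_j\overline{V_j}\Big)\\&+(1+g)\sum_{j<l}e^{-(c_j-c_l)\kappa}\operatorname{Re}\,(e^{-h}U_j-e^hV_j)\overline{(e^hU_l-e^{-h}V_l)} .\end{aligned}$$
Here $h=\delta\kappa$, $g=1/(e^\kappa-1)$, $U_j=\sum_ke^{i\kappa\operatorname{Im}z^j_k}$ and $V_j=\sum_ke^{i\kappa\operatorname{Im}w^j_k}$. Since $1-q^\delta\ge\delta(1-q)$, it suffices to prove $\mathcal Q(\kappa)\ge0$ for all $\kappa>0$ and all $U,V\in\mathbb C^m$.

Put $X=(U-V)\cosh h$ and $W=(U+V)\sinh h$. Then
$$\frac{\mathcal Q}{1+g}=\alpha_1|X|^2+\alpha_2|W|^2+\sum_{j<l}e^{-(c_j-c_l)\kappa}\operatorname{Re}\,(X_j-W_j)\overline{(X_l+W_l)},\tag3$$
where, using $\cosh h\le e^h$ and $\sinh h\le e^h(1-e^{-h})$,
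$$\alpha_1=(1-e^{-\kappa})\frac{e^{-h}+e^{-2h}}{2\cosh^2h}+e^{-\kappa}\ge e^{-4h},$$
$$\alpha_2=(1-e^{-\kappa})\frac{e^{-h}-e^{-2h}}{2\sinh^2h}-e^{-\kappa}\ge\frac{e^{-3h}}2\,\frac{1-e^{-d\kappa}}{1-e^{-h}}-e^{-d\kappa}.$$
By (1), $d\kappa\ge16m^2h$.

*Case $h\ge1/16$.* The last sum in (3) has modulus at most $(m-1)e^{-d\kappa}(|X|^2+|W|^2)$. Both $\alpha_1$ and $\alpha_2$ are at least $\frac12e^{-4h}-e^{-d\kappa}$. This suffices, because $e^{d\kappa-4h}\ge e^{m^2-1/4}\ge2m$.

*Case $h\le1/16$.* Now $e^{-4h}\ge3/4$. The matrix $(e^{-|c_j-c_l|\kappa})_{j,l}$ is positive semidefinite, so the terms of the last sum containing only $X$ total at least $-\frac12|X|^2$. The other terms have total modulus at most
$$e^{-d\kappa}\big(m|X||W|+m|W|^2\big)\le\tfrac14|X|^2+(m^2+m)e^{-d\kappa}|W|^2 .$$
We have $\alpha_1\ge3/4$. Since $1-e^{-d\kappa}\ge d\kappa e^{-d\kappa}$ and $1-e^{-h}\le h$, we also have $\alpha_2\ge(6m^2-1)e^{-d\kappa}$. So $\mathcal Q\ge0$ again. ∎

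For a general configuration, let $n$ be the number of $z$-points. Let $I$ be the sum of the moduli of the imaginary parts of all points.

**Lemma 4.** *In every sector, $|\Delta|\le C^{n+1}e^{CI}$. Consequently, if $|\Phi|\le K_ne^{CI}$, the terms of $\langle\Phi\rangle_{\sigma\tau}$ with a given $n$ contribute at most $C^{n+1}K_n/n!^2$, even with absolute values inside the integrals.*

*Proof.* Adding at most two points makes $|z^j|=|w^j|$ for all $j$. Adding a point with imaginary part $y_0$ multiplies $\Delta$ by one factor for each existing point $v$. By Stirling's formula, the logarithm of the modulus of this factor is at least
$$-C(1+|y_0-\operatorname{Im}v|)-C\big|\log|y_0-\operatorname{Im}v|\big|.$$
Apply Lemma 3 to the enlarged configuration, take logarithms, and average each $y_0$ over $[0,1]$. This proves the first claim.

The second follows because $|E_j|$ on the $z^j$-line and $1/|E_j|$ on the $w^j$-line are constant multiples of $e^{-t\delta y^2/2}$, where $y$ is the imaginary part. ∎

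## 3. A multipoint formula for the stochastic six-vertex model

Fix $r\in(0,1)$ and $a<b$. Put $\alpha=e^{\varepsilon a}$, $\beta=e^{-\varepsilon b}$ and $\pi_q=(1-q)/(1-qr^2)$.

We define a height function $H$ on $\mathbb Z_{\ge0}^2$ with $H(0,0)=0$. Its increments along the axes are independent Bernoulli variables, with odds $\mathbb P(1)/\mathbb P(0)$ equal to $\beta r$ on the horizontal axis and $\alpha r$ on the vertical axis. At a site $(N,M)$ with $N,M\geq1$, the *input* and *output* are
$$e=\big(H(N,M-1)-H(N-1,M-1),\ H(N-1,M)-H(N-1,M-1)\big),$$
$$e'=\big(H(N,M)-H(N-1,M),\ H(N,M)-H(N,M-1)\big).$$
The output equals the input, except that $(0,0)$ becomes $(1,1)$ with probability $r^2\pi_q$, and $(1,1)$ becomes $(0,0)$ with probability $\pi_q$. Different sites use independent coins. This is the stochastic six-vertex model with one family of edges complemented.

Let $\ell_0$ be independent of $H$, with $\mathbb P(\ell_0=k)\propto(\alpha\beta)^k/(q;q)_k$, where $(q;q)_k=\prod_{i=1}^k(1-q^i)$. For real $k$ put
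$$\Theta_k(s)=\sum_{l\in\mathbb Z+k}e^{-\varepsilon l(l-1)/2+\varepsilon ls}\Big/\sum_{l\in\mathbb Z+k}e^{-\varepsilon l(l-1)/2}.$$
For fixed $s$, $\Theta_k(s)\to1$ as $\varepsilon\to0$, uniformly in $k$. Completing the square gives $|\Theta_k(s)|\le C\exp\big(\frac\varepsilon2((\operatorname{Re}s)^2+\operatorname{Re}s)\big)$. In sector $(0,0)$ we have $\operatorname{Re}S_j=2\delta n_j$, so Lemma 3 gives
$$\Big|\Delta_q\prod_j\Theta_{k_j}(S_j)\Big|\le C^{n+1}.\tag4$$
This holds for every $\varepsilon>0$, with $C$ uniform in $\varepsilon\le1$ and in the $k_j$.

**Proposition 5.** *Let $c_j,\delta$ be as in Lemma 3. Assume $a<c_m-\delta$, $b>c_1+\delta$ and $\varepsilon(|c_j|+\delta)<\log(1/r)$ for all $j$. For integers $N\geq0$, $0\leq M_1\le\dots\le M_m$ and real $k_j$,*
$$\mathbb E\prod_j\frac1{(-q^{k_j-\ell_0-H(N,M_j)})_\infty}=\sum_{n_1,\dots,n_m\ge0}\frac{(\varepsilon/(1-q))^{2n}}{\prod_jn_j!^2}\int\Delta_q\prod_j\Theta_{k_j}(S_j)\frac{F_j(z^j)}{F_j(w^j)}\,dz\,dw.\tag5$$
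*Here $|z^j|=|w^j|=n_j$, all lines are cut to $|\operatorname{Im}|\le\pi/\varepsilon$, and*
$$F_j(z)=\Big(\frac{q^{k_j}}{(1-q)^2}\Big)^z\,\frac{(1+re^{\varepsilon z})^{M_j}}{(1+re^{-\varepsilon z})^N}\,\frac{\Gamma_q(b-z)}{\Gamma_q(z-a)}.$$

The proof occupies the rest of this section.

### 3.1 Hall–Littlewood representation

This representation is due to Borodin, Bufetov and Wheeler [BBW]; see [BMP] for Bernoulli boundaries. We prove the version needed here.

Let $P_\lambda,Q_\lambda$ be the Hall–Littlewood functions with parameter $q$ [Mac, Ch. III]. Let $\ell(\lambda)$ be the length of $\lambda$ and $m_i(\lambda)$ the multiplicity of $i\geq1$. In one variable the skew functions vanish unless $\nu/\mu$ is a horizontal strip, and then
$$P_{\nu/\mu}(r)=r^{|\nu|-|\mu|}\!\!\prod_{i:\,m_i(\mu)=m_i(\nu)+1}\!\!(1-q^{m_i(\mu)}),\qquad Q_{\nu/\mu}(r)=r^{|\nu|-|\mu|}\!\!\prod_{i:\,m_i(\nu)=m_i(\mu)+1}\!\!(1-q^{m_i(\nu)}).$$

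Put $s=r^2$. We claim that
$$\sum_{\nu:\,\ell(\nu)=k}P_{\nu/\lambda}(r)Q_{\nu/\mu}(r)=\frac{1-qs}{1-s}\sum_\kappa Q_{\lambda/\kappa}(r)P_{\mu/\kappa}(r)\,\mathrm{pr}\big(k\mid\ell(\kappa),\ell(\lambda),\ell(\mu)\big).\tag6$$
Here $\mathrm{pr}$ is the probability that the update rule gives height $k$ at the north-east corner of a square, given the south-west, north-west and south-east heights.

Summed over $k$, (6) is the skew Cauchy identity. If $\ell(\lambda)\ne\ell(\mu)$, at most one $k$ contributes and we are done. Suppose both lengths equal $l$. Let $L_0,L_1$ be the left side of (6) for $k=l,l+1$. Let $R_0,R_1$ be the sums of $Q_{\lambda/\kappa}P_{\mu/\kappa}$ over $\kappa$ of length $l,l-1$. Then
$$(1-s)(L_0+L_1)=(1-qs)(R_0+R_1).$$

Now apply the skew Cauchy identity to $\lambda+1^l$ and $\mu+1^l$, and delete the first column of the summation variable. By the formulas above, the preimages under this deletion have the following relative weights:

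- $\nu$ of length $l$: two preimages, with weights $1$ and $(1-q)s$;
- $\nu$ of length $l+1$: one preimage, with weight $s$;
- $\kappa$ of length $l$: one preimage, with weight $1$;
- $\kappa$ of length $l-1$: two preimages, with weights $1-q$ and $s$.

Hence
$$(1-s)\big((1+(1-q)s)L_0+sL_1\big)=(1-qs)\big(R_0+(1-q+s)R_1\big).$$
The two equations give $L_0=R_0+\frac{1-q}{1-s}R_1$. This is (6) for $k=l$, and the case $k=l+1$ follows by subtraction.

Let $\hat\alpha$ be the specialization with power sums $p_k=(-1)^{k-1}\alpha^k/(1-q^k)$. Then $Q_\lambda(\hat\alpha)$ and $P_\lambda(\hat\alpha)$ vanish unless $\lambda=1^k$, when they equal $\alpha^k$ and $\alpha^k/(q;q)_k$.

Place partitions on the vertices of a down-right lattice path from $(0,M_m)$ to $(N,0)$. Give them a weight equal to the product of $P_\lambda(\hat\alpha)$ at the start, $P_{\nu/\lambda}(r)$ for each right step $\lambda\to\nu$, $Q_{\nu/\mu}(r)$ for each down step $\nu\to\mu$, and $Q_\mu(\hat\beta)$ at the end.

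For the path along the axes, all partitions are columns. If the corner has length $k$ and the two ends have lengths $k+i$ and $k+i'$, the weight is $(\alpha\beta)^k(\alpha r)^i(\beta r)^{i'}/(q;q)_k$. So the lengths are distributed as $\ell_0+H$. By (6), this remains true each time a corner of the path is flipped.

Take the path through $(N,M_m)$. Let $\mathsf V_j$ be the union of $\hat\beta$ and $M_j$ copies of $r$. Let $\mathsf r_j$ consist of $M_j-M_{j-1}$ copies of $r$. Put
$$\Psi(\mathsf X)=\sum_{\lambda^1,\dots,\lambda^m}\frac{Q_{\lambda^1}(\mathsf V_1)\prod_{j\ge2}Q_{\lambda^j/\lambda^{j-1}}(\mathsf r_j)\ P_{\lambda^m}(\mathsf X)}{\prod_j(-q^{k_j-\ell(\lambda^j)})_\infty},\qquad\Pi(\mathsf X;\mathsf V)=\exp\sum_{k\geq1}\frac{1-q^k}kp_k(\mathsf X)p_k(\mathsf V).$$
We have shown that the left side of (5) equals $\Psi(\mathsf X_0)/\Pi(\mathsf X_0;\mathsf V_m)$, where $\mathsf X_0$ is the union of $\hat\alpha$ and $N$ copies of $r$.

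### 3.2 One difference operator

We use Macdonald operators, as in [BoC, Dim], and a comparison with Schur measures, as in [Bor]. Let $y_1,\dots,y_L$ be small distinct positive numbers with Vandermonde determinant $D$. Let $T_{c,J}$ multiply the variables $y_i$, $i\in J$, by $c$. For $u>0$ put
$$O_u=\frac1{(-uq^{-L})_\infty}\sum_{J\subset\{1,\dots,L\}}(uq^{-L})^{|J|}\,\frac{T_{q,J}D}D\,T_{0,J}.$$
The Hall–Littlewood case of Macdonald's eigenvalue relation [Mac, VI.3–4] says that
$$O_uP_\lambda=P_\lambda/(-uq^{-\ell(\lambda)})_\infty .$$
Let $\theta(v)=(v)_\infty(q/v)_\infty$.

**Lemma 6.** *Let $\hat w,\hat z$ run over circles about $0$ with $\max y_i<|\hat w|<|\hat z|<|\hat w|/q$. Let $G$ be holomorphic and zero-free on the closed disc bounded by the outer circle, with $G(0)=1$. Put $F(y)=G(y)/G(qy)$ and $\mathcal J(v)=G(v)\prod_i(1-y_i/v)$. Then*
$$\frac{O_u\prod_iF(y_i)}{\prod_iF(y_i)}=\sum_{n\ge0}\frac{[1]^{2n}}{n!^2}\oint\frac{\theta(-u\prod_i\hat z_i/\hat w_i)}{\theta(-u)}\,\frac{\prod_{i\ne k}(\hat z_i/\hat z_k)_\infty(\hat w_i/\hat w_k)_\infty}{\prod_{i,k}(\hat z_i/\hat w_k)_\infty(\hat w_k/\hat z_i)_\infty}\prod_{i=1}^n\frac{\mathcal J(\hat w_i)}{\mathcal J(\hat z_i)}\frac{d\hat z_i\,d\hat w_i}{\hat z_i\hat w_i}.$$

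*Proof.* Expand $\prod_iG(y_i)=\sum_\lambda s_\lambda[G]\,s_\lambda(y)$ in Schur polynomials. The series converges absolutely. Setting $y_i=0$ multiplies $\prod F$ by $G(qy_i)/G(y_i)$. So the left side equals
$$\frac{\prod_i(1+uq^{-L}T_{q,\{i\}})\big(D\prod_iG(y_i)\big)}{(-uq^{-L})_\infty\,D\prod_iG(y_i)}=\sum_\lambda\frac{s_\lambda[G]s_\lambda(y)}{\prod_iG(y_i)}\prod_{k\in\mathcal H(\lambda)}\frac1{1+uq^k},$$
where $\mathcal H(\lambda)=\mathbb Z\setminus\{\lambda_i-i:i\ge1\}\subset[-L,\infty)$.

By Okounkov's theorem [Oko] and particle–hole complementation, the total Schur weight of the event $\{k_1,\dots,k_n\}\subset\mathcal H(\lambda)$ is $\det[K(k_i,k_l)]$, where
$$K(k,k')=\oint\!\!\oint\frac{\mathcal J(\hat w)}{\mathcal J(\hat z)}\,\frac{\hat w^{-k}\hat z^{k'}}{1-\hat w/\hat z}\,\frac{d\hat z\,d\hat w}{\hat z\hat w}.$$
This is an identity of convergent power series in $y$, so the weights need not be positive.

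Write $\frac1{1+uq^k}=1-\frac{uq^k}{1+uq^k}$ and expand the product. Sum over the $k_i$ using Ramanujan's ${}_1\psi_1$ identity in the form
$$f(v):=-\sum_{k\in\mathbb Z}\frac{uq^kv^k}{1+uq^k}=\frac{[1]^2\,\theta(-uv)}{\theta(-u)\theta(v)},\qquad1<|v|<1/q .$$
The $n$th term then has integrand $\frac1{n!}\det[(1-\hat w_i/\hat z_k)^{-1}]\prod_if(\hat z_i/\hat w_i)\mathcal J(\hat w_i)/\mathcal J(\hat z_i)$. Symmetrizing in $\hat z$ replaces $\prod_i f(\hat z_i/\hat w_i)$ by $\frac1{n!}\det[f(\hat z_k/\hat w_i)]$.

Evaluate the first determinant by Cauchy's formula. Evaluate the second by Frobenius' formula (see [RS]):
$$\det\Big[\frac{\theta(cv_iv_k')}{\theta(c)\theta(v_iv'_k)}\Big]=\frac{\theta(c\prod_iv_iv'_i)}{\theta(c)}\,\frac{\prod_{i<k}v_kv_k'\,\theta(v_i/v_k)\theta(v'_i/v'_k)}{\prod_{i,k}\theta(v_iv'_k)}.$$
The identity $(1-1/v)\theta(v)=(v)_\infty(1/v)_\infty$ gives the stated product. ∎

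### 3.3 Proof of Proposition 5

For $\mathsf X=(y_1,\dots,y_L)$, the identity $P_\mu(y)\Pi(y;\mathsf r)=\sum_\lambda P_\lambda(y)Q_{\lambda/\mu}(\mathsf r)$ gives
$$\Psi(y)=O_{q^{k_m}}\,\Pi(y;\mathsf r_m)\cdots O_{q^{k_2}}\,\Pi(y;\mathsf r_2)\,O_{q^{k_1}}\,\Pi(y;\mathsf V_1).$$
Each operator acts on everything to its right. It is a finite sum of evaluations, so it commutes with sums and integrals.

Apply Lemma 6 successively, with $\hat z=-e^{\varepsilon z^l}$ and $\hat w=-e^{\varepsilon w^l}$ at step $l$. After each step the integrand is again a product over the $y_i$. At step $l$ the relevant function is
$$G(v)=\frac{(-\beta v)_\infty}{(1-rv)^{M_l}}\prod_{j<l}\frac{(v/\hat w^j)_\infty}{(v/\hat z^j)_\infty}.$$
It satisfies the hypotheses, because the circles of step $l$ lie inside all earlier circles and inside $|v|=\min(1/\beta,1/r)$. Its last factor produces exactly the cross terms of (2).

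By the Jacobi triple product, $\theta(-q^ke^{\varepsilon s})/\theta(-q^k)=q^{ks}\Theta_k(s)$. Therefore $\Psi(\mathsf X)/\Pi(\mathsf X;\mathsf V_m)$ equals the right side of (5) with $F_j$ replaced by
$$q^{k_jz}\,\frac{(1-r\hat z)^{M_j}}{(-\beta\hat z)_\infty}\,\exp\sum_{k\ge1}\frac{p_k(\mathsf X)}{k\hat z^k},\qquad \hat z=-e^{\varepsilon z}.\tag7$$
By (4), the iterated series converges absolutely and may be rearranged.

We pass to $\mathsf X_0$ by a device from [BCFV]. Multiply the identity by $\Pi(\mathsf X;\mathsf V_m)$. Its homogeneous components in $y$ are identities between polynomials in the $p_k$. They hold for every $L$, hence for every specialization.

Take $p_k=\zeta^kp_k(\mathsf X_0)$. We have $|p_k(\mathsf X_0)|\le C\max(\alpha,r)^k$, and all our circles have radius greater than $\max(\alpha,r)$. By (4), the right side is then holomorphic in a neighbourhood of $|\zeta|\le1$. So the identity holds at $\zeta=1$. There the exponential in (7) equals $(-\alpha/\hat z)_\infty(1-r/\hat z)^{-N}$, and (7) is a constant multiple of $F_j(z)$. The constant cancels in (5). ∎

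## 4. Convergence to the stochastic heat equation

The KPZ limit of the six-vertex model in [CGST] is taken in a different regime. We need $r$ fixed, so we prove the limit directly.

Let $\rho=r/(1+r)$ and $\chi=\rho(1-\rho)$. For a site $p=(N,M)$ put
$$t_p=\varepsilon^3\chi(1-2\rho)(N+M),\qquad x_p=\varepsilon^2\chi(M-N),$$
$$Z_\varepsilon(p)=\Lambda^{-N-M}q^{-H(p)},\qquad\Lambda=\frac{1+rq^{-1/2}}{1+rq^{1/2}} .$$
Taylor expansion gives
$$\log\Lambda=\varepsilon\rho+\varepsilon^3\chi(1-2\rho)/24+O(\varepsilon^5).\tag8$$

**Proposition 7.** *Fix $r$ and $a<b$. Suppose $(t_{p^j},x_{p^j})\to(t,x_j)$ as $\varepsilon\to0$. Then $(Z_\varepsilon(p^j))_j$ converges in law to $(Z(t,x_j))_j$ with Brownian data of drifts $a,b$.*

*Proof.* **Step 1: the linear equation.** Order sites by $N+M$ and then by $N$. The *past* of a site consists of the boundary data and the earlier sites. Put $\mathbf 1=(1,1)$,
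$$\omega=\frac{2r\sinh(\varepsilon/2)}{1-r^2+2r\sinh(\varepsilon/2)}\sim\frac{\varepsilon\chi}{1-2\rho},\qquad\bar\omega=1-\omega .$$
Checking the four possible inputs gives the four-point relation of Borodin and Gorin [BG]:
$$Z_\varepsilon(p)=\bar\omega Z_\varepsilon(N-1,M)+\bar\omega Z_\varepsilon(N,M-1)+\big(1-2\bar\omega+\eta(p)\big)Z_\varepsilon(p-\mathbf 1).\tag9$$
Here $\eta(p)$ is $\Lambda^{-2}q^{H(p-\mathbf 1)-H(p)}$ minus its conditional mean given the past.

Let $\gamma=\varepsilon(1-2\rho)$ and $\xi_\varepsilon=\gamma\eta$. Each site occupies area $v=2\varepsilon^5\chi^2(1-2\rho)$ in the $(t,x)$-plane. The update rule gives $|\xi_\varepsilon|\le C\varepsilon^2$ and
$$\mathbb E[\xi_\varepsilon(p)^2\mid\text{past}]=v\big(V(e)+O(\varepsilon)\big),\qquad V=\frac{r^2\mathbf 1_{(0,0)}+\mathbf 1_{(1,1)}}{2\rho^2},\tag{10}$$
where $e$ is the input at $p$. The mean of $V$ is $1$ when the two coordinates of $e$ are independent Bernoulli$(\rho)$.

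On the axes, $\log Z_\varepsilon$ is a random walk, and $\mathbb EZ_\varepsilon(p)^4\le e^{C|x_p|}$. By (8) and Donsker's theorem it converges to $\log Z(0,\cdot)$. Couple the boundary data with $B$ so that this convergence is almost sure and locally uniform, and include $B$ in the boundary data.

**Step 2: the noise.** If $\alpha\beta=1$, the product Bernoulli law is preserved at each site. The inputs along any antidiagonal are then independent and identically distributed (cf. [Agg]).

Order inputs by $e\preceq\tilde e$ if $e_1\le\tilde e_1$ and $e_2\ge\tilde e_2$. Running the model with common coins preserves this order, since the minimal and maximal inputs never change and the other two are incomparable. Our model therefore lies between the stationary models with parameters $(1/\beta,\beta)$ and $(\alpha,1/\alpha)$. Their densities are $\rho+O(\varepsilon)$. So each input differs from its stationary counterpart with probability $O(\varepsilon)$.

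It follows that the average of $V(e)$ over any fixed rectangle in $(0,\infty)\times\mathbb R$ tends to $1$ in probability. Apply the martingale central limit theorem conditionally on the boundary data. The sums of $\xi_\varepsilon$ over finitely many rectangles converge, jointly with the boundary data, to the integrals of a white noise independent of $B$.

**Step 3: the kernels.** Solve (9) by generating functions, whose denominator is $(1-\bar\omega s_1)(1-\bar\omega s_2)-\omega^2s_1s_2$. This gives
$$Z_\varepsilon(p)=Z^0_\varepsilon(p)+\sum_{\mathbf 1\le p'\le p}\gamma^{-1}R(p-p')\,Z_\varepsilon(p'-\mathbf 1)\,\xi_\varepsilon(p').\tag{11}$$
Here $R(N,M)$ is the probability that independent $\mathrm{Bin}(N,\omega)$ and $\mathrm{Bin}(M,\omega)$ variables are equal, and
$$Z^0_\varepsilon(N,M)=\mathbf E[Z_\varepsilon(N-T_M,0);T_M\le N]+\mathbf E[Z_\varepsilon(0,M-T_N);T_N\le M]-R(N,M).$$
The expectation $\mathbf E$ is over auxiliary variables with $\mathbf Es^{T_M}=(\bar\omega+\omega^2s/(1-\bar\omega s))^M$.

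We have $\omega(N+M)\sim t_p/\gamma^2$ and $\omega(N-M)^2/(N+M)\sim x_p^2/t_p$. So the local limit theorem for sums of Bernoulli variables gives
$$\gamma^{-1}R(p)\to\mathcal N_t(x)\quad\text{whenever }(t_p,x_p)\to(t,x),\ t>0.\tag{12}$$
For a uniform bound, tilt the difference of the binomials exponentially with parameter $(M-N)/(2(N+M))$. Then bound the largest atom of the tilted binomial with more trials. This gives
$$R(p)\le\frac C{\sqrt{1+\omega(N+M)}}\exp\Big(-\frac{\omega(N-M)^2}{4(N+M)}\Big)\le C\gamma\,\mathcal N_{3(t_p+\gamma^2)}(x_p).\tag{13}$$

For fixed real $\lambda$,
$$\log\mathbf Ee^{\lambda\varepsilon^2\chi(T_M-M)}=\lambda^2\varepsilon^3\chi(1-2\rho)M\,(1+O(\varepsilon)).$$
In the situation of (12) this tends to $\lambda^2t/2$, and the same holds for $T_N$. Together with the boundary estimates in Step 1, this gives
$$Z^0_\varepsilon(p)\to(\mathcal N_t*Z(0,\cdot))(x)\ \text{ in }L^2,\qquad\mathbb EZ_\varepsilon^0(p)^2\le Ce^{C|x_p|}.\tag{14}$$
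The limit holds in the situation of (12). The bound holds uniformly for bounded $t_p$.

**Step 4: the chaos series.** We follow the method of [AKQ]. Iterating (11) gives
$$Z_\varepsilon(p)=\sum_{k\geq0}\ \sum_{p_1,\dots,p_k}g_k\,\xi_\varepsilon(p_1)\cdots\xi_\varepsilon(p_k),\qquad g_k=Z^0_\varepsilon(p_1-\mathbf 1)\,\frac{R(p-p_k)}\gamma\prod_{i<k}\frac{R(p_{i+1}-\mathbf 1-p_i)}\gamma .$$
Here $g_0=Z^0_\varepsilon(p)$, and $R=0$ outside the quadrant.

Let $g$ be any boundary-measurable kernel supported on tuples with strictly increasing times. By (10) and orthogonality of martingale differences,
$$\mathbb E\Big(\sum g\,\xi_\varepsilon(p_1)\cdots\xi_\varepsilon(p_k)\Big)^2\le(Cv)^k\sum\mathbb Eg^2.\tag{15}$$

Sum $\mathbb Eg_k^2$ over the space variables using (13) and (14); the spatial mesh is $o(\gamma)$. Then compare the time sums with the Dirichlet integral of $\prod_i(t_{i+1}-t_i)^{-1/2}$. This gives
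$$v^k\sum\mathbb Eg_k^2\le C^{k+1}/\Gamma(1+k/2).$$
So the series may be truncated in $k$, uniformly in $\varepsilon$.

The same comparison applies to the tuples in which $t_{p_1}$ or some time gap is below $\kappa$, or some $|x_{p_i}|$ exceeds $1/\kappa$. Their contribution vanishes as $\varepsilon\to0$ and then $\kappa\to0$. On the remaining compact set, (12) and (14) show that $g_k$ converges uniformly, in $L^2$ of the boundary data, to the $k$th chaos kernel of $Z$.

By (15), we may therefore replace $g_k$, with arbitrarily small error, by a fixed step function with $B$-measurable values. Its steps may be taken to be products of rectangles with disjoint, increasing time intervals. For such a kernel the multiple sum is a polynomial in sums of $\xi_\varepsilon$ over rectangles. Step 2 gives its convergence to the corresponding iterated Itô integral, jointly in $k$ and $j$. ∎

## 5. The limit of the formula

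**Proposition 8.** *Take Brownian data with $a<c_m-\delta$ and $b>c_1+\delta$. Let $\mathsf G$ be an independent Gamma variable of shape $b-a$. Then $\mathbb Ee^{-Y/\mathsf G}=\langle A_0B_0\rangle_{00}$.*

*Proof.* Fix a small $r\le1/4$, to be specified below. Choose $p^j=(N,M_j)$ as in Proposition 7, and define $k_j$ by $q^{k_j}(1-q)^{-2}\Lambda^{N+M_j}=u_j$. We let $\varepsilon\to0$ in (5).

*Left side.* We have
$$\frac{q^{k_j-\ell_0-H(p^j)}}{1-q}=u_jZ_\varepsilon(p^j)\,\frac{1-q}{q^{\ell_0}} .$$
Since $\mathbb Eq^{k\ell_0}=\prod_{i=0}^{k-1}(1-q^{b-a+i})$, the method of moments gives $q^{\ell_0}/(1-q)\Rightarrow\mathsf G$. Also $1/(-(1-q)y)_\infty\to e^{-y}$ uniformly for $y\ge0$. By Proposition 7, the left side tends to $\mathbb Ee^{-Y/\mathsf G}$.

*Right side.* Let $\psi(s)=\log(1+re^s)$. Its first three derivatives at $0$ are $\rho$, $\chi$ and $\chi(1-2\rho)$. With (8), this gives the pointwise limit
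$$\tilde F_j(z):=(1+r)^{N-M_j}F_j(z)\to E_j(z)\,\frac{\Gamma(b-z)}{\Gamma(z-a)}.$$
Also $\Delta_q\to\Delta$ and $\Theta_{k_j}\to1$. By (4), dominated convergence applies once we show, for $|y|\le\pi/\varepsilon$ and small $\varepsilon$,
$$|\tilde F_j(c_j\pm\delta+iy)|^{\pm1}\le Ce^{-cy^2}.\tag{16}$$

For $s>0$,
$$1\le\frac{\Gamma_q(s)^2}{|\Gamma_q(s+iy)|^2}=\prod_{k\ge0}\Big(1+\frac{\sin^2(\varepsilon y/2)}{\sinh^2(\varepsilon(s+k)/2)}\Big)\le\prod_{k\ge0}\Big(1+\frac{y^2}{(s+k)^2}\Big)=\frac{\Gamma(s)^2}{|\Gamma(s+iy)|^2}.\tag{17}$$
So the $q$-Gamma factors contribute at most $Ce^{C|y|}$ to (16).

Now put $s=c_j\pm\delta$. The real part of $M_j\psi(\varepsilon z)-N\psi(-\varepsilon z)$ at $z=s+iy$, minus its value at $z=s$, is
$$-\sum_{k\ge1}\frac{(-1)^{k-1}r^k}k\,D_k\,(1-\cos k\varepsilon y),\qquad D_k=M_je^{k\varepsilon s}-Ne^{-k\varepsilon s}.$$
We have $\varepsilon^2\chi D_1\to x_j+ts/(1-2\rho)=\pm t\delta+O(r)$. For small $\varepsilon$ we also have $|\varepsilon^2\chi D_k|\le Ck2^k$, with $C$ independent of $r$. Since $1-\cos k\varepsilon y\le k^2(1-\cos\varepsilon y)$, the displayed expression equals
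$$-\frac r\chi\cdot\frac{1-\cos\varepsilon y}{\varepsilon^2}\cdot\big(\pm t\delta+O(r)+o(1)\big),$$
uniformly in $y$. Fix $r$ so small that the $O(r)$ term has modulus below $t\delta/2$. As $1-\cos\varepsilon y\ge2\varepsilon^2y^2/\pi^2$, this proves (16). ∎

## 6. Proof of Theorem 1

Put $\mathcal K_\nu(y)=\int_0^\infty g^{\nu-1}e^{-g-y/g}\,dg$. We first show that, for Brownian data with all drifts allowed in Theorem 1,
$$\mathbb E\,\mathcal K_{b-a}(Y)=\sum_{\sigma,\tau}C_{\sigma\tau}\langle A_\sigma B_\tau\rangle_{\sigma\tau}.\tag{18}$$
Proposition 8 is (18) for $a<c_m-\delta$ and $b>c_1+\delta$. As in the one-point argument of [BCFV], we continue analytically in the drifts.

### 6.1 The left side of (18) is entire in $(a,b)$

Let $Y_L$ be $Y$ for the initial data $e^{B}\mathbf 1_{[-L,L]}$. Let
$$\mathcal D_L=\exp\big(aB(L)-bB(-L)-L(a^2+b^2)/2\big).$$
By Jensen's inequality and the facts in Section 1.3, $Y_1$ has all negative moments, and so does its version with real drifts. Also $Y_{L+1}\ge Y_L$ and $\mathbb E(Y_{L+1}-Y_L)\le Ce^{-cL^2}$.

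For $\nu$ in a compact subset of $\mathbb C$, $|\mathcal K_\nu(y)|+|\mathcal K_\nu'(y)|\le C(1+y^{-C})$. For real $a,b$, the Cameron–Martin theorem and dominated convergence give
$$\mathbb E\,\mathcal K_{b-a}(Y)=\mathbb E[\mathcal D_1\mathcal K_{b-a}(Y_1)]+\sum_{L\ge1}\mathbb E\big[\mathcal D_{L+1}\big(\mathcal K_{b-a}(Y_{L+1})-\mathcal K_{b-a}(Y_L)\big)\big].$$
Each term is entire in $(a,b)$. The difference inside the sum has modulus at most $C(1+Y_1^{-C})(Y_{L+1}-Y_L)^{1/4}$. By Hölder's inequality with exponents $2,4,4$, the $L$th term is $O(e^{CL-cL^2})$, locally uniformly in $(a,b)\in\mathbb C^2$. So the sum is entire.

### 6.2 The right side of (18) is holomorphic

For complex $a,b$, read the indicators in $A_\sigma,B_\tau$ as conditions on real parts. Exclude $a=b$ if $m=1$. Then $C_{\sigma\tau}$ is finite whenever its sector is present.

By Lemma 4 and Stirling's formula, the right side is holomorphic wherever $\delta$ differs from the two *critical values* $|\operatorname{Re}a-c_m|$ and $|\operatorname{Re}b-c_1|$. We show that it does not depend on $\delta$. By continuity we may assume that the critical values are distinct.

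As $\delta$ varies in the range (1), the lines cross no singularity of $\Delta$. So each integral is constant between critical values. Let $\delta$ increase through a critical value. Below, ratios such as $A_1/A_0$ are taken without the indicators.

*Case $\delta=c_m-\operatorname{Re}a$.* Beforehand only $\sigma=0$ is present. The $w^m$-line moves left across the pole of $\Gamma(w-a)$ at $a$, which has residue $1$. A $w^m$-point placed at $a$ contributes to $\Delta$ the factor
$$\frac{\Gamma(z^m-a)\Gamma(a-z^m)}{\Gamma(w^m-a)\Gamma(a-w^m)}\prod_{j<m}\frac{\Gamma(z^j-a)}{\Gamma(w^j-a)}=\frac{A_1}{A_0},$$
where the lists contain the remaining points. This removes the pole for the other variables, so at most one residue is taken.

The point also contributes $1/E_m(a)$, and its factor in $B_\tau$ equals $C_{1\tau}/C_{0\tau}$. The $|w^m|$ choices of variable turn $|w^m|!$ into $(|w^m|-1)!$. Hence the residues from sector $(0,\tau)$ sum to $C_{1\tau}\langle A_1B_\tau\rangle_{1\tau}$. This is exactly the term whose indicator has just switched on.

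*Case $\delta=\operatorname{Re}a-c_m$.* Beforehand only $\sigma=1$ is present. The $z^m$-line moves right across the pole of $\Gamma(a-z)$ at $a$, which has residue $-1$. So the contribution again has a plus sign. A $z^m$-point at $a$ contributes the reciprocals of the factors above. The residues sum to $C_{0\tau}\langle A_0B_\tau\rangle_{0\tau}$, again the new term.

*Case $\delta=\operatorname{Re}b-c_1$.* The $z^1$-line moves right across the pole of $\Gamma(b-z)$. A $z^1$-point at $b$ contributes $B_1/B_0$ to $\Delta$, the factor $E_1(b)$, and the factor $C_{\sigma1}/C_{\sigma0}$ from $A_\sigma$. The residues from sector $(\sigma,0)$ give sector $(\sigma,1)$, with a plus sign.

*Case $\delta=c_1-\operatorname{Re}b$.* The $w^1$-line moves left across the pole of $\Gamma(w-b)$. A $w^1$-point at $b$ contributes the reciprocal factors. The residues from sector $(\sigma,1)$ give sector $(\sigma,0)$, with a plus sign.

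All these series converge absolutely, so the total is independent of $\delta$. Every $(a,b)$ admits a noncritical $\delta$. The right side of (18) is therefore holomorphic on $\mathbb C^2$, or on $\mathbb C^2\setminus\{a=b\}$ if $m=1$. These domains are connected, and the two sides agree on a nonempty open subset of $\mathbb R^2$. This proves (18).

### 6.3 Half-Brownian and narrow wedge data

Let $\phi_b(z)=b^z\Gamma(b-z)/\Gamma(b)$. As $b\to\infty$, $\phi_b\to1$ pointwise. By the product formula in (17), $C^{-1}e^{-C|\operatorname{Im}z|}\le|\phi_b(z)|\le C$ on each fixed vertical line, uniformly for large $b$.

In (18), replace $u$ by $bu$, divide by $\Gamma(b-a)$, and let $b\to\infty$. The left side is $\mathbb Ee^{-bY/\mathsf G}$. Here $b/\mathsf G\to1$ in probability, and $Y$ decreases to its half-Brownian version.

On the right only $\tau=0$ occurs, and
$$\frac{C_{\sigma0}\,b^SB_0}{\Gamma(b-a)}=\phi_b(a)^{-\sigma}\prod_j\frac{\phi_b(z^j)}{\phi_b(w^j)}\to1 .$$
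Lemma 4 gives dominated convergence, which proves part 2.

In part 2, replace $u$ by $|a|u$ and let $a\to-\infty$. Then
$$|a|Z(t,x)=\int_0^\infty\mathcal Z(t,x;y/|a|)\,e^{B(y/|a|)-y}\,dy\to\mathcal Z(t,x;0)\quad\text{in }L^2 .$$
Only $\sigma=0$ occurs, and $|a|^SA_0=\prod_j\phi_{|a|}(-w^j)/\phi_{|a|}(-z^j)\to1$, with the same domination. This proves part 1.

### 6.4 Inverting the transforms

Let $\mathcal C$ consist of the rays $2+\mathbb R_+e^{\pm2\pi i/3}$, oriented upward. Hankel's formula is $\int_{\mathcal C}e^{sy}s^{-w}ds=y^{w-1}/\Gamma(w)$ for $y>0$. It implies
$$|1/\Gamma(w)|\le C^{1+|\operatorname{Re}w|}\,\Gamma(1+|\operatorname{Re}w|)\,e^{\pi|\operatorname{Im}w|}.$$
We have $\sum_j|\operatorname{Re}S_j|\le2\delta n+C\le n/8+C$. So each of $1/\Gamma(b-a-S)$ and $\prod_j1/\Gamma(1-S_j)$ has modulus at most $C^{n+1}n!^{1/8}e^{\pi I}$. By Lemma 4, all the series in Theorem 1 converge absolutely.

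The same bounds, with $|u^s|\le|u|^{\operatorname{Re}s}e^{\pi|\operatorname{Im}s|}$, show that these series and (18) extend holomorphically to $u\in(\mathbb C\setminus(-\infty,0])^m$. When the $|u_j|$ are bounded below, their sums of absolute values are at most $C\exp(C\sum_j|u_j|^{1/2})$.

**Lemma 9.** *Let $k\ge0$ be a function on $(0,\infty)^l$ whose Laplace transform $K(s)$ is finite for $s_1,\dots,s_l\ge1$. Suppose $K$ extends holomorphically to $(\mathbb C\setminus(-\infty,0])^l$, with $|K(s)|\le C\exp(C\sum|s_j|^{1/2})$ when all $|s_j|\ge1$. Then $k(y)=\int_{\mathcal C^l}e^{s\cdot y}K(s)\,ds$ for almost every $y$.*

*Proof.* Convolve $k$ in each variable with the one-sided stable density whose Laplace transform is $e^{-\eta s^{2/3}}$. Fourier inversion on the lines $\operatorname{Re}s_j=2$ applies to the convolution. Since $\operatorname{Re}s^{2/3}\ge c|s|^{2/3}$ for $|\arg s|\le2\pi/3$, these lines can be deformed to $\mathcal C$. Let $\eta\to0$. The convolution tends to $k$ in $L^1_{\rm loc}$, and the contour integral converges by dominated convergence. ∎

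For part 3, put $\nu=b-a$ and $k(g)=g^{\nu-1}\mathbb Ee^{-Y/g}$. Its Laplace transform is $s^{-\nu}\mathbb E\,\mathcal K_\nu(sY)$. This is the right side of (18) with $s^{S-\nu}$ inserted in each bracket. Apply Lemma 9. Both sides are continuous in $g$, so we may take $g=1$. Fubini's theorem and Hankel's formula replace $s^{S-\nu}$ by $1/\Gamma(\nu-S)$, which proves part 3.

For part 4, let $k(y)=\mathbb P(Z(t,x_j)\le y_j\text{ for all }j)$. Its Laplace transform at $u$ is $\mathbb Ee^{-Y}/\prod_ju_j$. Lemma 9, Fubini's theorem and Hankel's formula replace each $u_j^{S_j-1}$ by $y_j^{-S_j}/\Gamma(1-S_j)$. The resulting series is continuous in $y$, and $k$ is right-continuous. So they agree everywhere. Setting $y_j=1/u_j$ completes the proof of Theorem 1. ∎
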